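\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\triv}{\{1\}}
\newcommand{\QZ}{\mathrm{QZ}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\proj}{proj}

\begin{document}

\title{Recovering buildings from compact open subgroups}
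\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-linear simple totally disconnected locally compact group can be determined by an arbitrarily small neighbourhood of the identity. Let $G$ be the type-preserving automorphism group of a thick, irreducible, locally finite, semi-regular right-angled building. We give a necessary and sufficient condition on the diagram and thicknesses for all isomorphisms between open subgroups of $G$ to extend to $G$. The same condition holds exactly when $G$ is the only compactly generated topologically simple group in its local isomorphism class. It is satisfied by all Bourdon buildings and by almost all diagrams. For the buildings satisfying it, we also solve the local isomorphism problem for a large class of groups with prescribed local actions.
\end{abstract}

\maketitle

\section{Introduction}

\begin{flushright}
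\begin{minipage}[t]{0.55\linewidth}\itshape\small
To see a World in a Grain of Sand

\hfill\upshape (William Blake, \emph{Auguries of Innocence})
\end{minipage}
\end{flushright}

Two totally disconnected locally compact (\tdlc) groups are \defbold{locally isomorphic} if they have isomorphic open subgroups. (All isomorphisms of topological groups are understood to be homeomorphisms.) It is a basic problem to decide how much of a group is determined by its local isomorphism class. Caprace, Marquis and Reid \cite{CMR} showed that certain compact subgroups, together with information on their conjugates, force a group to have infinitely many ends. The aim of this article is to exhibit a natural family of non-linear simple groups for which the local structure, with no further information, determines the whole group and the space on which it acts.

Let $\ms{S}$ be the class of nondiscrete compactly generated topologically simple \tdlc groups. Following Barnea, Ershov and Weigel \cite{BEW}, call a \tdlc group \defbold{rigid} if every isomorphism between compact open subgroups extends uniquely to an automorphism. The simple algebraic groups over local fields are rigid by work of Pink \cite{Pink}, and are determined within $\ms{S}$ by their local structure (see also \cite{CS}).

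Outside the algebraic case, the known results mostly point the other way. Smith \cite{Smith} found a local isomorphism class containing $2^{\aleph_0}$ groups in $\ms{S}$. The simple automorphism group of a regular tree is not rigid, being open in a Neretin group; the latter is rigid \cite{CDM}, but shares its local structure with the former. More generally, Garrido and Reid \cite{GR} embed every locally decomposable group in $\ms{S}$ as an open subgroup of a group of Neretin type. It was shown recently that $\ms{S}$ has $2^{\aleph_0}$ local isomorphism classes \cite{Many}. However, we know of no non-linear group in $\ms{S}$ that was previously shown to be alone in its class.

We work with right-angled buildings. Let $\Gamma$ be a finite simplicial graph with vertex set $I$. Write $\lk(i)$ for the set of neighbours of $i \in I$, and put $\st(i) = \lk(i) \cup \{i\}$. Given integers $q = (q_i)_{i \in I}$, there is a unique building $X = X(\Gamma,q)$ whose Weyl group is the right-angled Coxeter group with commutation graph $\Gamma$ and whose panels of type $i$ have $q_i$ chambers \cite{HP}. \emph{Throughout the article we assume that $q_i \ge 3$ for all $i$, that $\Gamma$ is not a join, and that $|I| \ge 3$.} In other words, $X$ is thick, irreducible and of rank at least three; rank two is the case of trees. The group $\Aut(X)$ of automorphisms, which may permute the types, contains the type-preserving subgroup $\Aut(X)^+$ with finite index. Caprace \cite{Cap} proved that $\Aut(X)^+$ is abstractly simple and belongs to $\ms{S}$, and that its open subgroups are all directly indecomposable exactly when it is one-ended. It is not linear, since it contains infinite direct products of nonabelian groups.

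\begin{definition}
The building $X(\Gamma,q)$ is \defbold{taut} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item For each $i \in I$, the set $I \setminus \st(i)$ spans a connected subgraph of $\Gamma$.
\item If $i \neq j$, then $\lk(j) \not\subseteq \st(i)$.
\item An automorphism of $\Gamma$ that preserves $q$ and fixes some $\st(i)$ pointwise is trivial.
\end{enumerate}
\end{definition}

\begin{theorem}[See Section~\ref{subsec:conclusion}]\label{intro:main}
Let $X = X(\Gamma,q)$ and $G = \Aut(X)^+$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $G$ is rigid;
\item every group in $\ms{S}$ that is locally isomorphic to $G$ is isomorphic to $G$;
\item $X$ is taut.
\end{enumerate}
When they hold, the abstract commensurator of every compact open subgroup of $G$ is $\Aut(X)$.
\end{theorem}

The Bourdon buildings, for which $\Gamma$ is a cycle of length at least $5$, are taut. Conditions (T1) and (T2) are the familiar ones under which the right-angled Artin group on $\Gamma$ has finite outer automorphism group. They hold for almost all graphs on $n$ vertices as $n \to \infty$ \cite{CF}, and so does (T3), since almost all graphs are asymmetric. On the other hand, one-endedness does not imply rigidity: two pentagons glued along the star of a vertex define a one-ended building that is not taut.

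In general the number of ends of a group in $\ms{S}$ cannot be read off from its local structure, as observed in \cite{CMR}. In the local isomorphism classes considered here, all large-scale invariants can. Neither simplicity nor compact generation has to be assumed.

\begin{corollary}\label{intro:envelope}
Let $X$ be taut and let $H$ be a \tdlc group locally isomorphic to $\Aut(X)^+$. Suppose that no nontrivial normal subgroup of $H$ is compact or discrete. Then $H$ is isomorphic to a group lying between $\Aut(X)^+$ and $\Aut(X)$. In particular, $H$ is compactly generated and quasi-isometric to $X$.
\end{corollary}

The main step is the following reconstruction theorem. It applies to the universal groups $\mc{U}(F)$ of De Medts, Silva and Struyve \cite{DMSS}, in which the local action on panels of type $i$ is prescribed to lie in a permutation group $F_i$ of degree $q_i$. Say $F = (F_i)_{i \in I}$ is \defbold{admissible} if each $F_i$ is transitive and its point stabilisers fix only one point. This includes all primitive non-regular local actions, and the full symmetric groups give $\mc{U}(F) = \Aut(X)^+$.

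\begin{theorem}[See Section~\ref{subsec:recovering}]\label{intro:reconstruction}
Let $X$ and $X'$ be taut, and let $\mc{U}(F) \le \Aut(X)^+$ and $\mc{U}(F') \le \Aut(X')^+$ with $F$ and $F'$ admissible. Then every isomorphism from an open subgroup of $\mc{U}(F)$ to an open subgroup of $\mc{U}(F')$ is conjugation by a unique isomorphism of buildings $X \to X'$.
\end{theorem}

\begin{corollary}\label{intro:classification}
Two groups $\mc{U}(F)$ and $\mc{U}(F')$ as in Theorem~\ref{intro:reconstruction} are locally isomorphic if and only if there is an isomorphism $\tau\colon (\Gamma,q) \to (\Gamma',q')$ such that, for every $i$, the point stabilisers of $F_i$ and $F'_{\tau(i)}$ are isomorphic as permutation groups.
\end{corollary}

The proof of Theorem~\ref{intro:reconstruction} has an algebraic half and a geometric half. The algebraic half uses centralisers of subgroups with open normaliser, as in the theory of the centraliser lattice \cite{CRW}, to find all but finitely many walls of $X$ inside any compact open subgroup. The geometric half shows that the missing walls can be put back in only one way. The latter statement is false for trees, and this is why Neretin groups exist. Its closest relatives are the quasi-isometric rigidity of Bourdon buildings \cite{BP} and Huang's reconstruction of right-angled Artin groups from their extension graphs \cite{Huang1}. Condition (T3) is a weighted form of Huang's star-rigidity \cite{Huang2}. We do not use these results in the proofs.

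Barnea, Ershov and Weigel \cite{BEW} expect complete Kac--Moody groups over finite fields to be rigid. We do not settle this, because the algebraic half of our argument needs automorphisms with prescribed support. The geometric half involves no group, which suggests the following.

\begin{question}
Let $X$ be taut and let $G$ be a closed strongly transitive subgroup of $\Aut(X)^+$. Is every isomorphism between open subgroups of $G$ induced by an automorphism of $X$?
\end{question}

\subsection*{Structure of the article}
Section~\ref{sec:prelim} collects background on germs of automorphisms, right-angled buildings and universal groups. Section~\ref{sec:near} contains the geometric extension theorem. In Section~\ref{sec:local} we recover walls from open subgroups, construct non-extendable local automorphisms when $X$ is not taut, and deduce the results above.

\section{Preliminaries}\label{sec:prelim}

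\subsection{Germs of automorphisms}\label{subsec:germs}

We refer to \cite{BEW,CDM} for the following. The \defbold{quasi-centre} $\QZ(G)$ of a \tdlc group $G$ is the subgroup of elements with open centraliser. The \defbold{group of germs} $\ms{L}(G)$ consists of the isomorphisms between open subgroups of $G$, where two are identified if they agree on an open subgroup. It is the abstract commensurator of any compact open subgroup of $G$.

Suppose that $\QZ(G) = \triv$. Then $G$ embeds in $\ms{L}(G)$, and $\ms{L}(G)$ is a \tdlc group with trivial quasi-centre in which $G$ is open. The group $G$ is rigid if and only if it is normal in $\ms{L}(G)$. If $H$ is locally isomorphic to $G$, then conjugation gives a continuous open homomorphism $H \to \ms{L}(G)$, whose kernel $\QZ(H)$ is discrete.

\subsection{Walls and wings}

Let $P$ be the graph product over $\Gamma$ of cyclic groups $P_i$ of order $q_i$, and for $J \subseteq I$ let $P_J = \langle P_j \mid j \in J \rangle$. The \defbold{chambers} of $X = X(\Gamma,q)$ are the elements of $P$. The \defbold{residues} of type $J$ are the cosets $gP_J$, and \defbold{panels} are the residues of type $\{i\}$. We identify $X$ with the graph in which distinct chambers are adjacent if they share a panel. Paths are called \defbold{galleries}, $d$ is the graph metric, and $N_r(A)$ is the closed $r$-neighbourhood of $A$. Two types \defbold{commute} if they are distinct and adjacent in $\Gamma$.

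A \defbold{wall} $M$ of type $i$ is the set of $i$-panels in a residue of type $\st(i)$. That residue is the \defbold{carrier} $R(M)$, and its chambers are said to lie \defbold{on} $M$. Thus each chamber lies on exactly one wall of each type. The fibres of the nearest point projection from $X$ to a panel of $M$ do not depend on the panel; they are the $q_i$ \defbold{wings} of $M$. A wall \defbold{cuts} a set if the set meets at least two of its wings, and \defbold{separates} two sets if they lie in different wings. A set $C$ is \defbold{gated} if every chamber $x$ has a projection $\proj_C(x) \in C$ that lies on a minimal gallery from $x$ to each chamber of $C$. Gated sets are convex.

The following facts are standard; see \cite[\S\S2--3]{Cap} and \cite[\S\S2 and 8]{Gen}.

\begin{enumerate}[label=(W\arabic*)]
\item Adjacent chambers are separated only by the wall of their common panel. A gallery is minimal if and only if it crosses no wall twice, if and only if its type is a reduced word in the Weyl group.
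\item Residues, wings and nonempty intersections of gated sets are gated. Finitely many pairwise intersecting gated sets have a common chamber. If $C$ is gated, then $d(x,C)$ is the number of walls separating $x$ from $C$. If $M$ cuts $C$, then $C$ contains a panel of $M$, and it contains every panel of $M$ that it meets.
\item Distinct walls $M$ and $N$ \defbold{cross} if $M$ cuts $R(N)$. This happens if and only if every wing of $M$ meets every wing of $N$. Crossing walls have commuting types and intersecting carriers, and conversely. If $M \neq N$ do not cross, then the wing of $M$ containing $R(N)$ and the wing of $N$ containing $R(M)$ cover $X$.
\item If $R_1,R_2$ are residues of types $J_1,J_2$, then $\proj_{R_1}(R_2)$ is a residue whose type is contained in $J_1 \cap J_2$, and it lies in a bounded neighbourhood of $R_2$. If $J_1 = J_2 = J$ and $\proj_{R_1}(R_2) = R_1$, then $R_1$ and $R_2$ lie in one residue of type $J \cup \{k \mid J \subseteq \lk(k)\}$.
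\end{enumerate}

Fix a base chamber $o$. A wing is \defbold{inner} if it contains $o$, and \defbold{outer} otherwise. From now on, ``almost all'' means all but finitely many. A given chamber lies in only finitely many outer wings.

\begin{lemma}\label{lem:helly}
A family of pairwise intersecting wings, almost all of which are inner, has nonempty intersection.
\end{lemma}

\begin{proof}
Let $C$ be the intersection of the outer members (or $X$, if there are none). By (W2), $C$ is gated and meets each inner member $a$. Since $a$ is convex and contains $o$, it contains $\proj_C(o)$.
\end{proof}

\begin{lemma}\label{lem:two_wings}
If two wings $a$ and $b$, possibly equal, meet, then $a \cap b$ contains infinitely many outer wings of each type.
\end{lemma}

\begin{proof}
Let $M,N$ be the walls of $a,b$ and let $x \in a \cap b$. As $|I| \ge 3$, the chamber $x$ lies on a wall $Q_1 \notin \{M,N\}$, say of type $k_1$. This wall has at least three wings, so one of them, $w_1$, contains neither $R(M)$ nor $R(N)$. Let $x_1 \in w_1$ belong to the $k_1$-panel of $x$.

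Since $\Gamma$ is not a join, there is a sequence $k_1,k_2,\dots$ in which every type occurs infinitely often and consecutive terms are distinct and do not commute. Choose $x_{l+1}$ to be $k_{l+1}$-adjacent to $x_l$, let $Q_{l+1}$ be the wall between them, and let $w_{l+1}$ be its wing containing $x_{l+1}$. By (W3), $w_l$ contains $R(Q_{l+1})$ and $w_{l+1}$. In particular no $Q_l$ equals $M$ or $N$, so every $x_l$ lies in $a \cap b$.

If $M$ cuts $w_n$, then $R(M)$ meets both $w_n$ and $X \setminus w_1$, so $M$ crosses $Q_1,\dots,Q_n$. For large $n$ this is impossible, as one of these walls has the same type as $M$. The same applies to $N$, so $w_n \subseteq a \cap b$ for large $n$. Finally $d(w_n, X \setminus w_1) \ge n$, so $w_n$ is eventually outer.
\end{proof}

The \defbold{support} of a set of automorphisms is the set of chambers moved by one of them. An automorphism $g$ \defbold{displaces} a set $A$ if $gA \cap A = \emptyset$.

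\begin{lemma}\label{lem:displace}
A nontrivial $g \in \Aut(X)$ displaces infinitely many outer wings. If $g \in \Aut(X)^+$ fixes $o$, then $\supp(g)$ is a union of wings displaced by $g$.
\end{lemma}

\begin{proof}
Suppose $gx \neq x$. Take disjoint wings $a \ni x$ and $b \ni gx$. Then $g$ displaces $a \cap g\inv b$, and Lemma~\ref{lem:two_wings} applies. For the second assertion, let $y$ be the first chamber moved by $g$ on a minimal gallery from $o$ to $x$. Then $g$ stabilises the panel shared by $y$ and its predecessor. It therefore displaces the wing of the corresponding wall that contains $y$, and this wing contains $x$.
\end{proof}

\subsection{Universal groups}

Let $\lambda_i\colon P \to P_i$ be the natural retraction. If $a$ is a wing of a wall $M$ of type $i$, then $\lambda_i$ is constant on $a \cap R(M)$, and its value is the \defbold{colour} of $a$. The colours identify the wings of $M$ with $P_i$. An element $g \in \Aut(X)^+$ maps the wings of $M$ to those of $gM$, and so defines a permutation of $P_i$, its \defbold{local action} at $M$. Given subgroups $F_i \le \Sym(P_i)$, the \defbold{universal group} $\mc{U}(F)$ is the closed subgroup of $\Aut(X)^+$ formed by the elements whose local actions at walls of type $i$ lie in $F_i$ for all $i$.

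For the rest of this section, $F$ is admissible, $G = \mc{U}(F)$, and $U = G_o$. For $H \le G$ and $A \subseteq X$, let $H[A]$ be the group of elements of $H$ supported in $A$. For a wing $a$, put $K_a = G[a]$. The next three lemmas are variations on well-known facts (compare \cite{Cap,DMSS}).

\begin{lemma}\label{lem:elementary}
Let $M$ be a wall of type $i$ and let $\pi \in F_i$. There is $e \in G$ with local action $\pi$ at $M$ that stabilises every panel of $M$ and fixes pointwise each wing of $M$ that it stabilises.
\end{lemma}

We call such an element \defbold{elementary} at $M$.

\begin{proof}
The map $\lambda = (\lambda_j)\colon X \to \prod_j P_j$ is a covering of graphs, the target being a product of complete graphs. Let $\pi$ act on the $i$-th factor. The closed galleries of $X$ are generated by triangles in panels and by squares of commuting types, and the images of these under $\pi\lambda$ lift to closed galleries. Hence $\pi$ lifts to some $e \in \Aut(X)^+$, which we may choose to stabilise a given panel of $M$. Its local actions are $\pi$ in type $i$ and trivial in other types, so it stabilises every panel of $M$. If $e$ stabilises a wing $a$ of $M$, then it fixes $a \cap R(M)$ pointwise, and we may redefine it to be the identity on $a$.
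\end{proof}

\begin{lemma}\label{lem:wing_groups}
Let $a$ and $b$ be wings.
\begin{enumerate}[label=(\roman*)]
\item $K_a$ is nonabelian.
\item $K_a \le K_b$ if and only if $a \subseteq b$, and $K_a \cap K_b = \triv$ if and only if $a \cap b = \emptyset$.
\item An open subgroup of $G$ contains $K_c$ for almost all outer wings $c$, and has trivial centraliser in $\Aut(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The wing $a$ contains the carrier of some wall, and hence all but one of the wings of that wall. By Lemma~\ref{lem:elementary} and admissibility, $K_a$ contains an element $e$ displacing a wing $c \subseteq a$. Likewise $K_c \neq \triv$, and $e$ does not centralise $K_c$. This proves (i). Part (ii) follows from (i) and Lemma~\ref{lem:two_wings}, since the complement of $b$ is a union of wings. For (iii), almost all outer wings avoid any given finite set. The assertion on centralisers then follows from Lemma~\ref{lem:displace}.
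\end{proof}

\begin{lemma}\label{lem:generation}
For every $A \subseteq X$, the group $U[A]$ is topologically generated by its elementary elements.
\end{lemma}

\begin{proof}
Enumerate the chambers by increasing distance from $o$. Let $1 \neq g \in U[A]$ and let $x$ be the first chamber moved by $g$. Then $g$ fixes a neighbour of $x$, so it stabilises a wall $M$ on which $x$ lies, and displaces the wing containing $x$. Let $e$ be elementary at $M$ with the same local action as $g$. Then $\supp(e) \subseteq \supp(g)$, and $e\inv g$ is supported in $\supp(g) \setminus \{x\}$. Iterating expresses $g$ as a convergent product of elementary elements of $U[A]$.
\end{proof}

\section{Near isomorphisms of buildings}\label{sec:near}

In this section $X$ and $X'$ are taut buildings, with base chambers $o$ and $o'$.

\begin{definition}
A \defbold{near isomorphism} from $X$ to $X'$ consists of a bijection $\phi\colon \mc{W} \to \mc{W}'$ between cofinite sets of walls of $X$ and $X'$, together with a bijection, also written $\phi$, from the wings of $M$ to those of $\phi M$ for each $M \in \mc{W}$. We require that inner wings go to inner wings, and that $a \cap b = \emptyset$ if and only if $\phi a \cap \phi b = \emptyset$.
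\end{definition}

Our goal is the following.

\begin{theorem}\label{thm:extension}
For every near isomorphism $\phi$ there is an isomorphism of buildings $\theta\colon X \to X'$ such that $\theta a = \phi a$ for every wing $a$ in the domain of $\phi$.
\end{theorem}

We shall first define $\theta$ away from the places where two of the missing walls come close together. So we begin by showing that galleries can avoid such places.

\subsection{Small sets}

Call $J \subseteq I$ \defbold{narrow} if $J \subsetneq \lk(i)$ for some $i$, and call a residue narrow if its type is. By (T2), a narrow set contains no set of the form $\lk(j)$. A subset of $X$ is \defbold{small} if it lies in a bounded neighbourhood of a finite union of narrow residues. Smallness is preserved by finite unions, bounded neighbourhoods and automorphisms.

\begin{lemma}\label{lem:graph}
If $J$ is narrow, or if $i \in J \subseteq \st(i)$ for some $i$, then $I \setminus J$ spans a nonempty connected subgraph of $\Gamma$.
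\end{lemma}

\begin{proof}
In both cases $J \subseteq \st(i)$ and $J \neq \lk(i)$, for a suitable $i$. The set $I \setminus \st(i)$ is nonempty and connected, and by (T2) it contains a neighbour of each $j \in \lk(i)$. If $i \notin J$, then $i$ has a neighbour in $\lk(i) \setminus J$.
\end{proof}

\begin{lemma}\label{lem:small}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $M \neq N$ are walls, then $N_r(R(M)) \cap N_r(R(N))$ is small for all $r$.
\item No residue of type $\lk(i)$ is small. Consequently, if $a$ is a wing of $M$, then $a \cap R(M)$ is not small, and no nonempty intersection of two wings is small.
\item If $M \neq N$, then infinitely many walls cross $M$ but not $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any residues $R_1,R_2$, the triangle inequality gives
\begin{equation}\label{eq:coarse}
N_r(R_1) \cap N_r(R_2) \subseteq N_{3r}(\proj_{R_1}(R_2)).
\end{equation}

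(i) Let $i,j$ be the types of $M,N$. Their carriers lie within distance $1$ of subresidues $R_1,R_2$ of types $\lk(i),\lk(j)$. If $\proj_{R_1}(R_2) = R_1$, then (W4) and (T2) give first $i=j$ and then $R(M) = R(N)$. So $\proj_{R_1}(R_2)$ is a proper subresidue of $R_1$, hence narrow.

(ii) Suppose $P_{\lk(i)}$ is small. Then it is covered by finitely many sets $gP_Jh$ with $J$ narrow, and each such set is a left coset of $h\inv P_J h$. By B.~H. Neumann's covering lemma \cite{Neumann}, some $h\inv P_J h$ contains a subgroup of finite index in $P_{\lk(i)}$. Given $j \in \lk(i)$, choose $j' \in \lk(i) \setminus \st(j)$ by (T2). The image of $h\inv P_J h$ under the retraction $P \to P_j \ast P_{j'}$ has finite index, hence is infinite, so $j \in J$. Thus $\lk(i) \subseteq J$, a contradiction. For the consequences, note that $a \cap R(M)$ is a residue of type $\lk(i)$, where $i$ is the type of $M$, and use Lemma~\ref{lem:two_wings}.

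(iii) By (i) and (ii), there are chambers $x$ on $M$ arbitrarily far from $R(N)$. The walls separating $x$ from $R(N)$ do not cross $N$, and at most $d(R(M),R(N))$ of them fail to cut $R(M)$.
\end{proof}

\begin{lemma}\label{lem:push}
Let $R$ be a narrow residue, let $r \ge 0$, and let $\gamma$ be a gallery with endpoints outside $N_r(R)$. There is a gallery with the same endpoints that avoids $N_r(R)$ and is contained in $\gamma \cup N_{2r+2}(\gamma \cap N_r(R))$.
\end{lemma}

\begin{proof}
Let $J$ be the type of $R$ and put $\rho(x) = d(x,R)$. A wall on which $x$ lies is \emph{level} at $x$ if it cuts $R$, \emph{descending} if it separates $x$ from $R$, and \emph{ascending} otherwise. Let $A(x)$ be the set of types of the ascending walls at $x$.

If $x \in R$, then $I \setminus A(x) = J$. Otherwise there is a descending wall at $x$. Let $Q$ be any such wall, and let $n$ be its type. By (W3), every other level or descending wall at $x$ crosses $Q$, so $n \in I \setminus A(x) \subseteq \st(n)$. In either case $A(x)$ is connected by Lemma~\ref{lem:graph}. Moreover, each $j \notin A(x)$ commutes with an element of $A(x)$. Indeed, if there is a descending wall of type $n \neq j$, this follows from (T2). If there is none, then $I \setminus A(x) \subseteq J \cup \{j\}$, while $\lk(j) \not\subseteq J$.

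Let $E(x)$ be the union of the residues containing $x$ whose type is a vertex or an edge of $A(x)$, with $x$ itself removed. Then $E(x)$ is connected and lies in $N_2(x)$, and $\rho > \rho(x)$ on $E(x)$. It contains every neighbour $y$ of $x$ with $\rho(y) > \rho(x)$. Suppose instead that $y$ is $j$-adjacent to $x$ and $\rho(y) = \rho(x)$. Then $j \notin A(x)$, so $j$ commutes with some $s \in A(x)$. The $s$-wall at $x$ is also an ascending wall at $y$. Hence the residue of type $\{j,s\}$ at $x$ contains adjacent chambers of $E(x)$ and $E(y)$.

Now let $l \le r$ and suppose that $\rho \ge l$ along a gallery with the given endpoints. By the previous paragraph, each maximal subgallery $x_1,\dots,x_m$ on which $\rho = l$ can be bypassed through $E(x_1) \cup \dots \cup E(x_m)$. Along the resulting gallery we have $\rho \ge l+1$. Doing this for $l = 0,\dots,r$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:connected}
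Let $Y$ be either $X$ or a wing, and let $S$ be small. There is a small set $S^+ \supseteq S$ such that any two chambers of $Y \setminus S^+$ are joined by a gallery in $Y \setminus S$.
\end{prop}

\begin{proof}
First let $Y = X$. We may assume $S = \bigcup_m N_r(R_m)$ for finitely many narrow residues $R_m$, and we use induction on their largest rank. After increasing $r$ and discarding some residues, no $R_m$ lies in a bounded neighbourhood of another. By (W4), $\proj_{R_m}(R_n)$ then has smaller rank than $R_m$ whenever $m \neq n$. Put
\[
T = \bigcup_{m \neq n} N_{3r+2}(R_m) \cap N_{3r+2}(R_n).
\]
By \eqref{eq:coarse}, the induction hypothesis provides a set $T^+$. (In rank $0$ at most one residue remains, and we take $T^+ = T = \emptyset$.) Let $S^+ = S \cup T^+$.

Two chambers outside $S^+$ are joined by a gallery $\gamma$ avoiding $T$. Apply Lemma~\ref{lem:push} to each $R_m$ in turn. The chambers introduced for $R_m$ lie within $2r+2$ of $\gamma \cap N_r(R_m)$. As $\gamma$ avoids $T$, they lie outside $N_r(R_n)$ for all $n \neq m$. So the modifications do not interfere with each other, and the final gallery avoids $S$.

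Now let $Y$ be a wing of $M$. The stabiliser $Z$ in $P$ of a panel of $M$ stabilises every panel of $M$ and permutes the wings of $M$ simply transitively. The map sending $x$ to the unique chamber of $Zx \cap Y$ takes adjacent chambers to adjacent or equal chambers. Apply the first case to the small set $ZS$, and compose the resulting galleries with this map.
\end{proof}

\subsection{Restoring the missing walls}

A wall \defbold{bounds} a gated set $C$ if its carrier meets $C$ but it does not cut $C$. Let $\beta(C)$ be the number of walls bounding $C$. A single chamber has $\beta = |I|$.

\begin{lemma}\label{lem:bounding}
Let $C$ be a finite gated set that is cut by a wall $M$. Then each wing of $M$ contains the carrier of a wall bounding $C$, and $\beta(C) > |I|$.
\end{lemma}

\begin{proof}
Let $i$ be the type of $M$, let $k \notin \st(i)$, and let $a$ be a wing of $M$. Starting in $C \cap a \cap R(M)$, follow a gallery of type $k,i,k,i,\dots$. By (W1) it is minimal and stays in $a$. By (W3) the walls it crosses do not cross $M$, so their carriers lie in $a$. The wall through which it leaves $C$ bounds $C$, by (W2).

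Again by (W2), every wall other than $M$ that bounds $C \cap a$ also bounds $C$. Each of the other wings of $M$ contributes a further wall, so
\[
\beta(C) \ge \beta(C \cap a) - 1 + (q_i - 1) > \beta(C \cap a).
\]
The last assertion follows by induction on $|C|$.
\end{proof}

Fix a near isomorphism $\phi\colon \mc{W} \to \mc{W}'$. Let $\mc{F}$ and $\mc{F}'$ be the finite sets of walls outside $\mc{W}$ and $\mc{W}'$. By (W3), $\phi$ preserves crossing. A \defbold{cell} of $X$ is a maximal set of chambers not cut by any wall in $\mc{W}$, and cells of $X'$ are defined likewise. Cells are finite and gated. By Lemma~\ref{lem:helly}, the formula
\[
\phi C = \bigcap \{\phi a \mid a \supseteq C \text{ is a wing of a wall in } \mc{W}\}
\]
defines a bijection from the cells of $X$ to those of $X'$.

The walls bounding a cell $C$ belong to $\mc{W}$. A wall $N \in \mc{W}$ bounds $C$ if and only if there is a cell $D$ that is separated from $C$ by $N$ and by no other wall in $\mc{W}$. In that case the panels of $N$ give a bijection between $C \cap R(N)$ and $D \cap R(N)$. It follows that $\phi$ takes the walls bounding $C$ to those bounding $\phi C$.

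Both buildings have cells consisting of one chamber. Indeed, carriers are cosets of subgroups of infinite index, so finitely many cannot cover the building \cite{Neumann}. By Lemma~\ref{lem:bounding} these are exactly the cells minimising $\beta$. Hence $|I| = |I'|$, and $\phi$ matches the one-chamber cells of $X$ with those of $X'$. The next lemma treats the next simplest cells.

\begin{lemma}\label{lem:panel}
Let $\sigma$ be a panel of a wall $M \in \mc{F}$, and suppose that no chamber of $N_1(\sigma)$ lies on another wall in $\mc{F}$. Then $\sigma$ is a cell, $\phi\sigma$ is a panel of a wall $M' \in \mc{F}'$, and there is a bijection $f\colon \sigma \to \phi\sigma$ with the following property. If $x \in \sigma$ lies on $N \neq M$, then $f(x)$ lies on $\phi N$, and $\phi N$ crosses $M'$ if and only if $N$ crosses $M$.
\end{lemma}

\begin{proof}
Clearly $\sigma$ is a cell. Let $i$ be its type. The walls bounding $\sigma$ are the walls $N_j$ of type $j \in \lk(i)$ whose carriers contain $\sigma$, and the walls $N_{k,x}$ of type $k \notin \st(i)$ at the chambers $x \in \sigma$. These are all distinct.

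A chamber $k$-adjacent to $x$, with $k \notin \st(i)$, lies on no wall in $\mc{F}$. So it forms a cell, and its image is a one-chamber cell. Hence $\phi\sigma \cap R(\phi N_{k,x})$ is a single chamber. If $k,k' \notin \st(i)$ commute, then $\phi N_{k,x}$ and $\phi N_{k',x}$ cross, and by (W2) their carriers meet inside $\phi\sigma$. By (T1), the chamber is therefore independent of $k$. Call it $f(x)$.

By (T2), each $N_j$ crosses some $N_{k,x}$, so the same argument shows that $f(x)$ lies on $\phi N_j$. We have now found $|I|-1$ walls in $\mc{W}'$ on which $f(x)$ lies. Since $|\phi\sigma| > 1$, the remaining wall at $f(x)$ belongs to $\mc{F}'$. In particular $f(x)$ does not lie on $\phi N_{k,y}$ for $y \neq x$, so $f$ is injective.

Let $Q$ be any wall cutting $\phi\sigma$, and fix $x \in \sigma$. By Lemma~\ref{lem:bounding}, each wing of $Q$ not containing $f(x)$ contains the carrier of a wall bounding $\phi\sigma$. That wall is not one of the $\phi N_j$, so the wing contains some $f(y)$. Thus $f(\sigma)$ meets every wing of $Q$, and consequently $Q$ crosses every $\phi N_j$.

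Let $M'$ be the wall in $\mc{F}'$ at $f(x)$, and let $i'$ be its type. It crosses each $\phi N_j$. It crosses no $\phi N_{k,x}$, because $\phi\sigma \cap R(\phi N_{k,x})$ is a single chamber. Hence $\lk(i')$ is exactly the set of types of the walls $\phi N_j$. By (T2) for $X'$, every wall cutting $\phi\sigma$ now has type $i'$. So $\phi\sigma$ is a panel of $M'$. Finally, $f$ is onto because $f(\sigma)$ meets every wing of $M'$.
\end{proof}

Let $S_0$ be the set of chambers within distance $2$ of the carriers of two distinct walls in $\mc{F}$. It is small by Lemma~\ref{lem:small}. If $x \notin S_0$, then the cell $[x]$ containing $x$ is either $\{x\}$ or a panel as in Lemma~\ref{lem:panel}. In both cases we have defined a chamber $f(x) \in \phi[x]$. It lies on $\phi N$ whenever $x$ lies on $N \in \mc{W}$.

\begin{lemma}\label{lem:types}
There are a small set $S_1 \supseteq N_1(S_0)$ and an isomorphism $\tau\colon (\Gamma,q) \to (\Gamma',q')$ with the following property. For all $x \notin S_1$ and $j \in I$, the map $f$ takes the $j$-panel of $x$ bijectively to the $\tau(j)$-panel of $f(x)$. If the first panel belongs to $N \in \mc{W}$, then the second belongs to $\phi N$; otherwise the second belongs to a wall in $\mc{F}'$.
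\end{lemma}

\begin{proof}
Let $x,y \notin S_0$ be adjacent across $N \in \mc{W}$. Let $z$ be the neighbour of $f(x)$ across $\phi N$ that belongs to $\phi[y]$. We claim that $z = f(y)$. Both chambers lie in $\phi[y] \cap R(\phi N)$. This set is a single chamber unless $[y]$ is a panel of a wall $M \in \mc{F}$ crossing $N$. In that case (T2) gives a wall $N_1 \neq M$ at $y$ that crosses $N$ but not $M$. Then $x$ lies on $N_1$, so $f(x)$ lies on $\phi N_1$, and hence so does $z$. Since $\phi[y] \cap R(\phi N_1) = \{f(y)\}$, the claim follows.

Together with Lemma~\ref{lem:panel}, this shows that for $x \notin N_1(S_0)$ the map $f$ takes the panels of $x$ bijectively to the panels of $f(x)$, and preserves the crossing relation between their walls. So it induces an isomorphism $\tau_x\colon (\Gamma,q) \to (\Gamma',q')$.

Suppose $x,y \notin N_1(S_0)$ are $j$-adjacent. Then $\tau_x(j) = \tau_y(j)$, so $\tau_x$ and $\tau_y$ map $\st(j)$ onto the same set. For $k \in \st(j)$ the $k$-walls at $x$ and $y$ coincide, and at most one of these walls is in $\mc{F}$. Thus $\tau_x$ and $\tau_y$ agree on $\st(j)$ with at most one exception, hence with none. By (T3), $\tau_x = \tau_y$. Proposition~\ref{prop:connected} now shows that $\tau_x$ is constant outside a small set.
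\end{proof}

We use $\tau$ to identify $I$ with $I'$. So far, distant parts of one wall in $\mc{F}$ might be sent to different walls in $\mc{F}'$. The next lemma excludes this. Its proof uses the fact that each wall has at least two outer wings.

\begin{lemma}\label{lem:matching}
Let $M \in \mc{F}$ have type $i$. There is a small set $S_M \supseteq S_1$ such that, for every wing $a$ of $M$, no wall of type $i$ in $\mc{F}'$ cuts $f\big((a \cap R(M)) \setminus S_M\big)$.
\end{lemma}

\begin{proof}
We use downward induction on $d(o,R(M))$ over the finite set $\mc{F}$. First let $a$ be outer. Let $\mc{F}_a$ be the set of walls of type $i$ in $\mc{F}$ whose carriers lie in $a$. These are farther from $o$ than $M$ is, and by (W3) their inner wings contain $R(M)$. Put $S = S_1 \cup \bigcup_{N \in \mc{F}_a} S_N$. By Proposition~\ref{prop:connected}, any two chambers $x,y \in a \cap R(M)$ outside a certain small set are joined by a gallery $\gamma$ in $a \setminus S$. Walls of the same type do not cross, so any wall of type $i$ in $\mc{F}$ crossed by $\gamma$ belongs to $\mc{F}_a$.

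Mark those chambers of $\gamma$ that lie in the inner wing of every $N \in \mc{F}_a$. In particular $x$ and $y$ are marked. Let $u,v$ be consecutive marked chambers. There are two cases.
\begin{itemize}
\item The step after $u$ crosses no wall in $\mc{F}_a$. Then it ends at $v$. By Lemma~\ref{lem:types}, no wall of type $i$ in $\mc{F}'$ separates $f(u)$ from $f(v)$.
\item The step after $u$ crosses some $N \in \mc{F}_a$. As no other wall of type $i$ cuts $R(N)$, the chamber $v$ is the one at which $\gamma$ first returns to the inner wing of $N$. Both $u$ and $v$ lie on $N$ and in its inner wing, so the same conclusion holds by induction.
\end{itemize}
Hence no wall of type $i$ in $\mc{F}'$ separates $f(x)$ from $f(y)$.

Choose a small set $S' \supseteq S_1$ that works for all outer wings of $M$, and put $S_M = N_1(S')$. Let $x,y \notin S_M$ lie on $M$ and in its inner wing, let $\sigma_x,\sigma_y$ be their $i$-panels, and let $Q \in \mc{F}'$ have type $i$. For each outer wing $a$ of $M$, the chambers $f(\sigma_x \cap a)$ and $f(\sigma_y \cap a)$ lie in the same wing of $Q$. There are at least two such $a$, so $Q$ cuts both of the panels $f(\sigma_x)$, $f(\sigma_y)$ or neither. If it cuts neither, they lie in the same wing of $Q$. If it cuts both, then $f(x)$ and $f(y)$ lie in the one wing of $Q$ that contains no $f(\sigma_x \cap a)$ with $a$ outer. In either case $Q$ does not separate $f(x)$ from $f(y)$.
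\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Let $S_2 = N_1(S_1 \cup \bigcup_{M \in \mc{F}} S_M)$. For $M \in \mc{F}$, there are panels of $M$ not contained in $S_2$, by Lemma~\ref{lem:small}(ii). By Lemmas~\ref{lem:types} and~\ref{lem:matching}, $f$ sends all of them to panels of a single wall $\phi M \in \mc{F}'$, and induces a bijection $a \mapsto \phi a$ from the wings of $M$ to those of $\phi M$.

The map $\phi\colon \mc{F} \to \mc{F}'$ is onto. Indeed, let $Q \in \mc{F}'$. By Lemma~\ref{lem:two_wings}, there are wings $a_1,a_2$ of walls in $\mc{W}$ such that $Q$ separates $\phi a_1$ from $\phi a_2$. Since $a_1$ and $a_2$ are not small, Proposition~\ref{prop:connected} gives a gallery from $a_1$ to $a_2$ avoiding $S_2$. Its image under $f$ crosses $Q$, so $Q = \phi M$ for some $M \in \mc{F}$. Thus $|\mc{F}'| \le |\mc{F}|$. By symmetry equality holds, and $\phi$ is now a bijection between the sets of all walls of $X$ and $X'$. It preserves types by Lemma~\ref{lem:types}, since no carrier is small.

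Next, for every wing $a$ we have $f(x) \in \phi a$ for all $x \in a$ outside a small set. For wings of walls in $\mc{W}$ this holds by construction. If $a$ is a wing of $M \in \mc{F}$, use Proposition~\ref{prop:connected} to join $x$ to a chamber on $M$ by a gallery in $a \setminus S_2$. The image of this gallery ends in $\phi a$, and does not cross $\phi M$ because $\phi$ is injective.

By Lemma~\ref{lem:small}(ii), it follows that $\phi a$ meets $\phi b$ whenever $a$ meets $b$. Hence, by Lemma~\ref{lem:helly}, for each $x \in X$ there is a unique chamber $\theta(x)$ in $\bigcap_{a \ni x} \phi a$. A wall $M$ separates $x$ from $y$ if and only if $\phi M$ separates $\theta(x)$ from $\theta(y)$. So $\theta$ is injective and maps each panel onto a panel of the same type. As $X'$ is connected, $\theta$ is onto. It is therefore an isomorphism of buildings, and $\theta a = \phi a$ for every wing $a$.
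\end{proof}

\section{Local isomorphisms}\label{sec:local}

\subsection{Recovering wings from an open subgroup}\label{subsec:recovering}

In this subsection $X$ is taut, $G = \mc{U}(F)$ with $F$ admissible, and $V$ is an open subgroup of $U = G_o$. Fix $n$ such that $V$ contains the pointwise stabiliser $U_n$ in $G$ of $N_n(o)$. Put
\[
\mc{C}(V) = \{\CC_V(L) \mid L \le V \text{ has open normaliser}\}.
\]
A nontrivial member of $\mc{C}(V)$ is \defbold{irreducible} if it is not topologically generated by the members properly contained in it. Two subgroups \defbold{overlap} if they intersect nontrivially and neither contains the other. These notions refer only to the topological group $V$, and we shall use them to describe the groups $K_a$.

\begin{lemma}\label{lem:centralisers}
Every $C \in \mc{C}(V)$ satisfies $C = V[\supp C]$. If $A$ is a union of wings of one wall, then $V[A] \in \mc{C}(V)$.
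\end{lemma}

\begin{proof}
Let $L \le V$ have open normaliser. We show by the usual double commutator argument that
\begin{equation}\label{eq:centraliser}
\CC_V(L) = V[X \setminus \supp L],
\end{equation}
which gives the first assertion. One inclusion is clear. Suppose that $g \in V$ and $l \in L$ have intersecting supports. By Lemmas~\ref{lem:two_wings}, \ref{lem:displace} and~\ref{lem:wing_groups}, there is a wing $c$, displaced by both $g$ and $l$, such that $K_c$ normalises $L$. For $u,v \in K_c$ we have $[u,v] = [[u,l],v] \in L$, where $[u,v] = uvu\inv v\inv$. Since $K_c$ is nonabelian, $L$ has a nontrivial element supported in $c$, and this element does not commute with $g$.

For the second assertion take $L = V[X \setminus A]$, which is normalised by the open stabiliser of $A$ in $V$. Suppose $g \in V$ is not supported in $A$. Then a wing displaced by $g$ meets a wing disjoint from $A$, and their intersection contains a wing $c$ with $K_c \le L$. So $g$ does not centralise $L$. Hence $\CC_V(L) = V[A]$.
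\end{proof}

A \defbold{block} of a wall $M$ is the support of a nontrivial element of $U$ that is elementary at $M$. A block $A$ is thus a union of at least two outer wings of $M$, and $A = \supp G[A]$. By admissibility, every outer wing of $M$ lies in a block of $M$.

\begin{lemma}\label{lem:irreducible}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every irreducible member of $\mc{C}(V)$ contained in $U_n$ has the form $G[A]$ for a block $A$.
\item Let $a$ be an outer wing of $M$, and let $A$ be minimal among the blocks of $M$ containing $a$. If $G[A] \le V$, then $G[A]$ is an irreducible member of $\mc{C}(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $C \in \mc{C}(V)$ lies in $U_n$, then its support avoids $N_n(o)$, so $C = U[\supp C]$. By Lemma~\ref{lem:generation}, $C$ is topologically generated by the groups $G[A]$ for blocks $A \subseteq \supp C$. These belong to $\mc{C}(V)$, so if $C$ is irreducible it is one of them.

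(ii) Let $D \in \mc{C}(V)$ be contained in $G[A]$. Each $g \in D$ fixes the inner wing of $M$ pointwise, so it permutes the wings of $M$. If $ga \neq a$, then the wings of $M$ displaced by $g$ form a block containing $a$. By minimality $\supp D = A$, and so $D = G[A]$. Thus all members properly contained in $G[A]$ stabilise $a$, whereas $G[A]$ does not.
\end{proof}

It remains to split a block into its wings.

\begin{lemma}\label{lem:crossing_graph}
Let $a$ be a wing. The walls whose carriers lie in $a$ form an infinite connected graph under the crossing relation.
\end{lemma}

\begin{proof}
Let $M$ be the wall of $a$, and let $i$ be its type. The walls in question are those that cut $a$ and do not cross $M$. The gallery used in Lemma~\ref{lem:bounding} crosses infinitely many of them. For $x \in a$, let $J(x)$ be the set of types of the walls at $x$ that equal or cross $M$.

If $x$ lies on $M$, then $J(x) = \st(i)$. Otherwise the last step of a minimal gallery from $x$ to $R(M)$ crosses a wall $Q$ of some type $k \notin \st(i)$, which separates $x$ from $R(M)$. Every wall at $x$ that crosses $M$ then crosses $Q$. So $J(x) \subseteq \lk(i) \cap \lk(k)$, which is narrow by (T2). In both cases Lemma~\ref{lem:graph} shows that the walls of our graph on which $x$ lies span a nonempty connected subgraph.

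If $x,y \in a$ are $j$-adjacent, their subgraphs share a wall. If $j \notin J(x)$, it is the wall between $x$ and $y$. Otherwise take the wall at $x$ of some type in $\lk(j) \setminus \st(i)$. As $a$ is connected, the lemma follows.
\end{proof}

\begin{prop}\label{prop:recognition}
Let $A$ be a block of $M$ such that $C = G[A] \le U_n$. Form the graph whose vertices are the irreducible members of $\mc{C}(V)$ contained in $C$, with edges joining those that overlap. Its infinite components correspond bijectively to the wings $a$ of $M$ contained in $A$. Moreover, $K_a$ is the smallest member of $\mc{C}(V)$ containing all the groups in the component corresponding to $a$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:irreducible}(i), each vertex is $G[B]$ for a block $B \subseteq A$ of some wall $N$. The wings in $B$ avoid the inner wing of $M$. So by (W3), either $N = M$, or both $R(N)$ and $B$ lie in a single wing $a \subseteq A$ of $M$. In the second case we say that the vertex is \emph{inside} $a$.

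There are finitely many vertices with $N = M$. Each of them contains, or intersects trivially, any vertex inside a wing. Vertices inside different wings intersect trivially. On the other hand, by Lemma~\ref{lem:irreducible}(ii), every wall with carrier in $a$ gives at least one vertex inside $a$. If $B_1,B_2$ are blocks of crossing walls, then neither contains the other, and $B_1 \cap B_2$ contains a wing by Lemma~\ref{lem:two_wings}. So $G[B_1]$ and $G[B_2]$ overlap. By Lemma~\ref{lem:crossing_graph}, the vertices inside $a$ therefore form one infinite component.

The group $K_a$ belongs to $\mc{C}(V)$ and contains these vertices. Let $D \in \mc{C}(V)$ also contain them. By Lemma~\ref{lem:irreducible}(ii), $\supp D$ contains every outer wing of every wall with carrier in $a$. Each $x \in a \setminus R(M)$ lies in such a wing, as one sees from a wall separating $x$ from $R(M)$. Now $K_a$ fixes $R(M)$ pointwise, since it fixes all but one chamber of each panel of $M$. Hence $K_a \le V[\supp D] = D$.
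\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:reconstruction}]
Let $G' = \mc{U}(F')$, and let $\psi\colon O \to O'$ be an isomorphism between open subgroups of $G$ and $G'$. It restricts to an isomorphism $V \to V'$ between open subgroups of $U$ and $U' = G'_{o'}$. Choose $n$ with $U_n \le V$ and $U'_n \le V'$.

Let $a$ be an outer wing and choose a block $A \supseteq a$ as in Lemma~\ref{lem:irreducible}(ii). For almost all $a$, the group $G[A]$ lies in $U_n \cap \psi\inv(U'_n)$. Then $G[A]$ is irreducible, hence so is its image, and $\psi(G[A]) = G'[A']$ for a block $A'$. Applying Proposition~\ref{prop:recognition} on both sides gives
\[
\psi(K_a) = K_{\phi a}
\]
for an outer wing $\phi a$ of $X'$. The same applies to $\psi\inv$. By Lemma~\ref{lem:wing_groups}(ii), this formula defines a bijection $\phi$ between cofinite sets of outer wings, which preserves inclusion and disjointness in both directions.

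By (W3), the walls of two outer wings cross if and only if the wings meet and neither contains the other. So $\phi$ preserves this relation. By Lemma~\ref{lem:small}(iii), two outer wings belong to the same wall if and only if, up to finitely many exceptions, they are in this relation with the same outer wings. Hence $\phi$ and $\phi\inv$ preserve the relation of belonging to the same wall.

After discarding finitely many walls, we obtain a bijection between cofinite sets of walls, which we extend by sending inner wings to inner wings. Two inner wings always meet. By (W2), an outer wing is disjoint from the inner wing of $N$ if and only if it is contained in an outer wing of $N$. So $\phi$ is a near isomorphism. By Theorem~\ref{thm:extension}, it is induced by an isomorphism $\theta\colon X \to X'$.

Let $g \in V$. For almost all outer wings $a$ we have
\[
K_{\psi(g)\theta a} = \psi(gK_ag\inv) = \psi(K_{ga}) = K_{\theta g a}.
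\]
Thus $g\inv\theta\inv\psi(g)\theta$ stabilises almost all outer wings, and is trivial by Lemma~\ref{lem:displace}. So $\psi(g) = \theta g \theta\inv$ for $g \in V$. For arbitrary $g \in O$, the elements $\psi(g)$ and $\theta g\theta\inv$ now act in the same way by conjugation on an open subgroup of $G'$. They are equal by Lemma~\ref{lem:wing_groups}(iii), which also gives the uniqueness of $\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:classification}]
Let $V \le U$ be open. For almost all walls $M$ of type $i$, the stabiliser of $M$ in $V$ induces on the wings of $M$ exactly the stabiliser in $F_i$ of the colour of the inner wing. So the condition is necessary by Theorem~\ref{intro:reconstruction}.

Conversely, suppose it holds, and identify $X'$ with $X$ by means of $\tau$. Fix a point $p_i \in P_i$ for each $i$, and let $L_i$ be its stabiliser in $F_i$. At each wall of type $i$, relabel the wings by an element of $F_i$ so that the inner wing is labelled $p_i$. With respect to this labelling $\mu$, the group $U$ consists of the type-preserving automorphisms that fix $o$ and have all local actions in the groups $L_i$. By hypothesis, the stabiliser of $o$ in $\mc{U}(F')$ has the same description for another labelling $\mu'$ that gives inner wings the labels $p_i$.

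List the walls by increasing distance of their carriers from $o$. An element of $\Aut(X)^+$ that is elementary at $M$ and fixes $o$ stabilises every wing of every earlier wall, and can induce any permutation of the outer wings of $M$. Correcting one wall at a time therefore gives a convergent product that fixes $o$ and carries $\mu$ to $\mu'$. So the two stabilisers of $o$ are conjugate in $\Aut(X)^+$.
\end{proof}

\subsection{Twisting along a residue}

We now turn to the converse. The construction is modelled on the partial conjugations of graph products.

\begin{prop}\label{prop:twist}
If $X$ is not taut, then $G = \Aut(X)^+$ is not rigid.
\end{prop}

\begin{proof}
Suppose we have a partition $X = D_1 \sqcup R \sqcup D_2$, with no chamber of $D_1$ adjacent to a chamber of $D_2$, and an element $t \in \Aut(X)$ preserving each part. Let $O$ be the group of those $g \in G$ that preserve each part and commute with $t$ on $R$. Define $\psi(g)$ to be $tgt\inv$ on $D_1 \cup R$ and $g$ on $D_2 \cup R$. Then $\psi$ is an automorphism of $O$, and
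\begin{equation}\label{eq:twist}
\psi(K_a) = K_{ta}, \qquad \psi(K_b) = K_b \qquad \text{for all wings } a \subseteq D_1,\ b \subseteq D_2.
\end{equation}
In each case below, $O$ is open. If $G$ were rigid, some $\alpha \in \Aut(G)$ would agree with $\psi$ on a compact open subgroup, and hence on $O$, as $\QZ(G) = \triv$. We derive a contradiction.

\emph{Case 1: \textup{(T1)} or \textup{(T2)} fails.} We first find $i \in J \subseteq \st(i)$ such that $I \setminus J$ is disconnected. If (T1) fails at $i$, take $J = \st(i)$. If $\lk(j) \subseteq \st(i)$ with $j \neq i$, then $j$ is isolated in the complement of $\st(i) \setminus \{j\}$, and this set will do unless its complement is $\{j\}$. In that event $I \setminus \st(i) = \{j\}$. Since $|I| \ge 3$ and $\Gamma$ is not a join, some $k \in \lk(i)$ does not commute with $j$, and we take $J = \st(i) \setminus \{k\}$.

Write $I \setminus J = I_1 \sqcup I_2$, with both parts nonempty and no edges between them. Let $R = P_J$, and let $M$ be the wall of the panel $P_i$. For $l = 1,2$, consider the walls bounding $R$ whose type lies in $I_l$, and let $D_l$ be the union of their wings disjoint from $R$. The walls used for $D_1$ do not cross those used for $D_2$, so by (W3) we get a partition of the required kind. It is preserved by the stabiliser of $R$ in $G$.

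Let $t$ be elementary at $M$, with a transposition as local action. On $R = P_i \times P_{J \setminus \{i\}}$, the element $t$ acts only on the first factor, while the pointwise stabiliser of the panel $P_i$ acts only on the second. So $O$ is open.

Let $w$ be a wing of $M$ fixed by $t$, and let $s$ be elementary at $M$ and such that $t$ displaces $sw$. By Lemma~\ref{lem:two_wings} there are wings $a \subseteq D_1 \cap w$ and $b \subseteq D_2 \cap w$. We have $ta = a$. By \eqref{eq:twist} and Lemma~\ref{lem:wing_groups}(ii), $\alpha(s)$ maps $a$ to $tsa$ and $b$ to $sb$. However, every gallery from $y \in D_1$ to $z \in D_2$ meets $R$, so
\[
d(y,z) = d(y,R) + d(\proj_R(y),\proj_R(z)) + d(z,R).
\]
For $y \in sa$ and $z \in sb$, the two projections have the same $P_i$-coordinate. Replacing $y$ by $ty$ changes this coordinate of $\proj_R(y)$ and no other. Hence $d(tsa,sb) = d(sa,sb)+1 = d(a,b)+1$. This is impossible, since $\alpha(s)$ is an isometry.

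\emph{Case 2: \textup{(T3)} fails.} Let $\tau \neq 1$ be an automorphism of $(\Gamma,q)$ fixing $\st(i)$ pointwise. It induces an automorphism $t$ of $P$, and hence of $X$, that permutes the types as $\tau$ does and fixes $R = P_{\st(i)}$ pointwise. Let $M$ be the wall of the panel $P_i$, and let $w$ be a wing of $M$. Put $D_1 = w \setminus R$ and $D_2 = X \setminus (w \cup R)$. Again $O$ contains the pointwise stabiliser of $P_i$.

By Lemma~\ref{lem:two_wings}, $D_1$ contains a wing $a$ whose type is moved by $\tau$. Let $s$ be elementary at $M$ and displace $w$, so that $sa \subseteq D_2$. By \eqref{eq:twist}, $\alpha(s)$ maps $ta$ to $sa$. These wings have different types, which is impossible since $\alpha(s) \in G$.
\end{proof}

\subsection{Groups with the same local structure}\label{subsec:conclusion}

Let $G = \Aut(X)^+$. Besides the simplicity of $G$ \cite[Theorem~1.1]{Cap}, we need the main theorem of De Medts and Silva \cite{DMS}: \emph{every proper open subgroup of $G$ is contained with finite index in the stabiliser of a proper residue}. Neither result requires $X$ to be taut.

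\begin{lemma}\label{lem:open}
An open subgroup $H$ of $\Aut(X)$ with no nontrivial compact normal subgroup contains $G$.
\end{lemma}

\begin{proof}
Otherwise $H \cap G$ stabilises a proper residue $R$. The kernel of its action on $R$ is compact. It is nontrivial by Lemmas~\ref{lem:two_wings} and~\ref{lem:wing_groups}, since some wing is disjoint from $R$. As $H \cap G$ is normal of finite index in $H$, the finitely many $H$-conjugates of this kernel normalise each other. Their product is a nontrivial compact normal subgroup of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:envelope}]
By Theorem~\ref{intro:reconstruction} we have $\ms{L}(G) = \Aut(X)$. The discrete normal subgroup $\QZ(H)$ is trivial, so $H$ is isomorphic to an open subgroup of $\Aut(X)$ by Section~\ref{subsec:germs}. Now apply Lemma~\ref{lem:open}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
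Suppose $X$ is taut. By Theorem~\ref{intro:reconstruction} we have $\ms{L}(G) = \Aut(X)$. This is the final assertion of the theorem, and it gives (i) because $G$ is normal in $\Aut(X)$. A group $H \in \ms{S}$ has no nontrivial compact or discrete normal subgroup. If it is locally isomorphic to $G$, then by Corollary~\ref{intro:envelope} it has an open normal subgroup isomorphic to $G$, so $H \cong G$. Thus (iii) implies (i) and (ii). Proposition~\ref{prop:twist} shows that (i) implies (iii).

It remains to show that (ii) implies (i). Suppose $G$ is not rigid, so that it has a conjugate $G_1 \neq G$ in $\ms{L}(G)$. By Lemma~\ref{lem:open}, $G$ has no proper open simple subgroup. So $G$ is properly contained in the compactly generated open subgroup $H = \langle G,G_1 \rangle$ of $\ms{L}(G)$.

Let $N$ be a normal subgroup of $H$ and let $1 \neq h \in N$. Since $\ms{L}(G)$ has trivial quasi-centre, some $u \in G \cap h\inv G h$ does not commute with $h$. Then $1 \neq [h,u] \in N \cap G$, so $G \le N$. In the same way $G_1 \le N$, and hence $H$ is simple. Thus $H \in \ms{S}$ is locally isomorphic to $G$. It is not isomorphic to $G$, because it does have a proper open simple subgroup. So (ii) fails.
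\end{proof}

\end{document}
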